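\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Random cluster model on high-dimensional lattices]{Random cluster model on high-dimensional lattices:\\ first order transitions start at $q=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The random cluster model with cluster weight $q$ has a first order phase transition for every real $q>2$ on complete graphs and on regular graphs of large girth. It is a long-standing conjecture that $q=2$ is also the threshold on $\Z^d$ in high dimensions.

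We show that for every $Q$ there is a $d_0$ such that the nearest-neighbor model on $\Z^d$ has a first order phase transition for all $d\geq d_0$ and all real $q\in(2,Q]$. The dimension does not depend on $q-2$, and there is no such transition at $q=2$. The proof uses two $2$-spin models contained in the random cluster model. A rearrangement inequality takes the place of reflection positivity, which fails for non-integer $q$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a finite graph. For $\omega\subseteq E$ let $k(\omega)$ be the number of clusters, that is, connected components, of $(V,\omega)$. The random cluster measure and its partition function are
$$\phi_{G,q,w}(\omega)=\frac{q^{k(\omega)}w^{|\omega|}}{Z_G(q,w)},\qquad Z_G(q,w)=\sum_{\omega\subseteq E}q^{k(\omega)}w^{|\omega|}.$$
Our subject is the free energy of the lattice $\Z^d$,
$$\ln\Phi_{\Z^d,q,w}=\lim_{n\to\infty}n^{-d}\ln Z_{T_n}(q,w),\qquad T_n=(\Z/n\Z)^d .$$
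The model has a \emph{first order phase transition} at $w$ if this function is not differentiable there. For $q\geq1$ this happens exactly when the free and wired infinite-volume measures $\phi^0_{q,w}$ and $\phi^1_{q,w}$ are different. Let $\theta(w)$ be the $\phi^1_{q,w}$-probability that the origin lies in an infinite cluster.

Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} computed the analogous limit for regular graphs of large girth and $q\geq 2$. They found a first order transition for every real $q>2$. Such graphs are a mean-field substitute for the lattice, where the threshold is conjectured to be $q=2$ for all $d\geq6$, see \cite[Section 6.4]{Gri}. Our main result is that in high dimensions first order transitions do start at $q=2$. Let $\beta_c$ be the critical inverse temperature of the Ising model on $\Z^d$, and let $w_I=e^{2\beta_c}-1$.

\begin{Th}\label{main}
For every $Q>2$ there is a $d_0$ with the following property. If $d\geq d_0$ and $q\in(2,Q]$ is real, then there is a $w_t\in(w_I,(q-1)w_I)$ such that

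(i) $\phi^0_{q,w_t}\neq\phi^1_{q,w_t}$, and $w\mapsto\Phi_{\Z^d,q,w}$ is not differentiable at $w_t$,

(ii) $\theta(w_t)-\theta(w_t-)\geq\min(q-2,1/d)^C$, where $C$ is an absolute constant.
\end{Th}

For $q=2$ the free energy is differentiable everywhere \cite{AF,Bod}, so the lower end of the range is exact. The main point is that $d$ stays fixed as $q\downarrow2$. In this limit the jump is expected to vanish and the correlation length to diverge, so a mean-field approximation whose error depends only on $d$ cannot detect the transition. The parts of the conjecture that we do not prove are listed in Section~\ref{sec:remarks}.

\subsection{Related works}
The threshold $q=2$ was established for complete graphs by Bollob\'as, Grimmett and Janson \cite{BGJ}, and for wired regular trees by H\"aggstr\"om \cite{Hag1}. For regular graphs of large girth, see \cite{BBC} and the later work \cite{BDS,DZ}. On $\Z^2$ the threshold is $q=4$ \cite{DST,DGHMT}.

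For $d\geq3$ there are two kinds of results. If $q$ is large in terms of $d$, the transition is of first order by Koteck\'y and Shlosman \cite{KS} for integer $q$, and by Laanait, Messager, Miracle-Sol\'e, Ruiz and Shlosman \cite{LMMRS} for real $q$. The work closest to ours is that of Biskup and Chayes \cite{BC}, who treated each \emph{integer} $q\geq3$ for $d\geq d_0(q)$. Long-range Potts models were treated in \cite{BCC,GM}. The proof in \cite{BC} rests on reflection positivity, which is false for non-integer $q$ \cite{Bis}. To our knowledge, no $q\in(2,3)$ was known to give a first order transition in any dimension.

\subsection{Plan of the paper}
Color the clusters red, blue and grey with probabilities $1/q$, $1/q$ and $(q-2)/q$. This produces two $2$-spin models. The red set is a log-supermodular system; it is the one behind the rank $2$ approximation of \cite{BBC}. Given the grey set, red and blue form an Ising model.

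The first model controls interfaces. We take all translates and reflections of an event and sort the copies at every vertex. This shows that the locally averaged density of red is very unlikely to vary in space. Sorting was used by Ruozzi \cite{Ruo} to bound partition functions of graph covers. Here it gives a substitute for the chessboard estimate.

The second model shows that the local magnetization cannot stay near a small value $m>0$. If it did, then an inequality of Aizenman, Barsky and Fern\'andez \cite{ABF} would force the Ising susceptibility to be at least about $m^{-2}$. But when $q>2$, the amount of grey reveals the density of the large red clusters, up to the noise in the colors of the small clusters. A variant of the argument of Aizenman, Kesten and Newman \cite{AKN} bounds this noise, and gives a susceptibility of at most about $m^{-1.8}$. A Peierls argument combines the two estimates.

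\medskip
\noindent\textbf{Notations.}
We identify a vertex set with the subgraph it induces. We write $e(S)$ for the number of edges in $S$, and $e(S,S')$ for the number of edges between $S$ and $S'$. Sums over $x\sim y$ run over ordered pairs of neighbors. On a torus, $\overline f$ is the average of a function $f$, and $\overline S$ is the density of a set $S$. Also, $\langle f,g\rangle=\sum_xf(x)g(x)$ and $Jf(x)=\sum_yJ(y)f(x+y)$.

Throughout, $q=2+\eps\leq Q$, the dimension $d$ is large in terms of $Q$, and
$$w\in I=[w_I,(q-1)w_I],\qquad \beta=\tfrac12\ln(1+w),\qquad \Lambda=\max(d^{60},1/\eps).$$
The letter $C$ denotes absolute constants, and $a\lesssim b$ means $a\leq\Lambda^Cb$. Put
$$m=\Lambda^{-C_*},\qquad h_0=m^{20},\qquad X_0=m^{40},\qquad L=\lceil m^{-50}\rceil,\qquad\delta=m^{150}.$$
No exponent hidden in $\lesssim$ will depend on $C_*$. So we can choose the absolute constant $C_*$ such that every hidden factor is at most $m^{-1/100}$. We choose $d_0$ last. In particular $d\ln L\leq\Lambda$.

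\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:two} introduces the two models, and Section~\ref{sec:kernel} constructs the kernel used for local averaging. The two estimates are proved in Sections~\ref{sec:rough} and~\ref{sec:flat}, and combined in Section~\ref{sec:proof}.

\section{Two $2$-spin models}\label{sec:two}

We use the FKG inequality, Holley's criterion and the following facts from \cite[Chapters 3--5]{Gri}. We have $\phi_{2,2w/q}\leq\phi_{q,w}\leq\phi_{2,w}$ stochastically. The measures $\phi^0_{q,w}$ and $\phi^1_{q,w}$ are mixing, have at most one infinite cluster, and coincide for all but countably many $w$. The first is left-continuous in $w$ and the second is right-continuous. The function $\theta$ is non-decreasing and right-continuous.

\subsection{The Ising model}
Let $\langle\cdot\rangle_{G,b,h}$ be the Ising measure with weights $\exp(b\sum_{xy\in E}s_xs_y+h\sum_xs_x)$, where $b,h\geq0$. Put $\tau_{G,b}(x,y)=\langle s_xs_y\rangle_{G,b,0}$, and let this be $0$ if $x$ or $y$ is not in $G$. It equals the probability of $x\leftrightarrow y$ under $\phi_{G,2,e^{2b}-1}$. On $\Z^d$ let $M(b,h)$ be the magnetization, and let $\tau_c$ be the free two-point function at $\beta_c$. We need the following known results; \cite{FFS} is a general reference.

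\begin{enumerate}
\item[(I1)] (Griffiths; Griffiths, Hurst and Sherman) Correlations increase with the couplings and with $h$. The function $\langle s_x\rangle$ is concave in $h$, and $\partial_bM\leq2d\,\partial_hM$.
\item[(I2)] (Lebowitz) The derivative of $\tau(x,y)$ in the coupling of an edge $uv$ is at most $\tau(x,u)\tau(v,y)+\tau(x,v)\tau(u,y)$.
\item[(I3)] (Simon and Lieb, in the form of \cite{DT}) If $x\in S$ and $x'\notin S$, then
$$\tau_{G,b}(x,x')\leq b\sum_{\substack{y\in S,\ z\notin S\\ y\sim z}}\tau_{S,b}(x,y)\tau_{G,b}(z,x'),\qquad
\langle s_x\rangle\leq\sum_{y\in S}\tau_{S,b}(x,y)\Big(h+b\sum_{\substack{z\notin S\\ z\sim y}}\langle s_z\rangle\Big).$$
The second inequality is the first one with a ghost vertex as $x'$.
\item[(I4)] (\cite{DT}) For finite $S\ni0$ we have $\beta_c\sum_{y\in S,\,z\notin S,\,y\sim z}\tau_{S,\beta_c}(0,y)\geq1$. For $b>\beta_c$ we have $M(b,0+)^2\geq1-\beta_c^2/b^2$.
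\item[(I5)] (Infrared bound \cite{FSS}) We have $\beta_c\leq1/d$, and as a quadratic form $\tau_c$ is at most the Green function of simple random walk. Moreover $\tau_c(0,y)\leq\tau_c(0,x)$ if $\|y\|_\infty\geq\|x\|_1$, by \cite{MMS}.
\item[(I6)] (Aizenman and Fern\'andez \cite{AF}) We have $M(\beta_c,h)\leq Ch^{1/3}$ for $d\geq5$.
\end{enumerate}

The constant in (I6) does not depend on $d$. Indeed, let $\mathsf B=\sum_x\tau_c(0,x)^2$. The bound comes from integrating the inequality $-\partial_h^2M\geq c\,h(\partial_hM)^4$ of \cite{AF}, which holds for $b<\beta_c$ as long as $M\geq2\mathsf Bh$. Here $c$ depends only on upper bounds for $\mathsf B$ and $db$, and both are bounded uniformly in $d\geq5$ by (I5).

By (I4) and (I5) we have $\frac1{2d}\leq\beta_c\leq\frac1d$. Hence $\frac1d\leq w\leq\frac{3Q}d$ and $\beta_c\leq\beta\leq\beta_c+\frac{2\eps}d$.

\subsection{Coloring the clusters}
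Let $\PP_G$ be the joint law of $\omega\sim\phi_{G,q,w}$ and of independent cluster colors, as in the introduction. Let $R$ be the red set and $\sigma=\1_R$. Let $W$ be the set of red and blue vertices. We use three functions of the color of a vertex:
$$\begin{array}{c|ccc}
&\text{red}&\text{blue}&\text{grey}\\ \hline
\psi&1&-1/(q-1)&-1/(q-1)\\
\gamma&1&1&-2/\eps\\
s&1&-1&0
\end{array}$$
Each has mean zero. Note that $\psi$ is determined by $R$, and $\gamma$ is determined by $W$. The next lemma is known, see \cite{CM,Hag2}.

\begin{Lemma}\label{colors}
(a) The law of $R$ is $\mu(R)\propto(1+w)^{e(R)}Z_{G-R}(q-1,w)$. Given $R$, the configuration $\omega$ is Bernoulli percolation with parameter $p=w/(1+w)$ on $R$, and has law $\phi_{G-R,q-1,w}$ on $G-R$. Given $W$, the function $s$ has law $\langle\cdot\rangle_{W,\beta,0}$.

(b) The function $R\mapsto Z_{G-R}(q-1,w)$ is log-supermodular, and hence so is $\mu$.

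(c) Adding or deleting an edge of $G$ changes each $\mu(R)$ by a factor of at most $1+w$.
\end{Lemma}

\begin{proof}
A colored configuration has weight $w^{|\omega|}$ times a factor $q-2$ for each grey cluster. Summing gives (a), and this also works for edge-dependent weights. The function $\1[\omega\subseteq E(U)]\,w^{|\omega|}(q-1)^{k(\omega)+|U|-|V|}$ is log-supermodular in $(U,\omega)$, and its sum over $\omega$ is $Z_U(q-1,w)$. Marginals preserve log-supermodularity, so (b) follows. For (c), a new edge multiplies each weight in (a) by a factor in $[1,1+w]$.
\end{proof}

For a field $\lambda:V\to\mathbb R$ let $\mu_\lambda\propto\mu\,e^{\langle\lambda,\sigma\rangle}$, and let $\Cov_\lambda$ be the covariance under $\mu_\lambda$.

\begin{Lemma}\label{step}
There is a $c=c(Q)>0$ such that if $G$ has maximum degree at most $2d$ and $\|\lambda\|_\infty\leq1$, then $\Var_\lambda(\sigma_x)\geq c$ and
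$$\Cov_\lambda(\sigma_x,\sigma_y)\geq\frac c{2d}\sum_{z\sim x}\Cov_\lambda(\sigma_z,\sigma_y).$$
The same holds for the Ising model with $b=1/(4Qd)$ and $h=0$.
\end{Lemma}

\begin{proof}
Let $f$ be the conditional mean of $\sigma_x$ given all other spins. The log-odds $\ln\frac f{1-f}$ is bounded in terms of $Q$. It is increasing, and it grows by at least $\ln(1+w)$ when a neighbor of $x$ turns red. So $f-\frac c{2d}\sum_{z\sim x}\sigma_z$ is increasing for small $c$. Now use the FKG inequality and $\Cov_\lambda(\sigma_x,\sigma_y)\geq\Cov_\lambda(f,\sigma_y)$, which is an equality if $y\neq x$. The Ising case is identical.
\end{proof}

\section{A smoothing kernel}\label{sec:kernel}

We need an averaging kernel that is very spread out, but is comparable with the correlations of the model up to a factor $\Lambda$. Below $T$ is any torus of side at least $L$.

\begin{Prop}\label{kernel}
There are an integer $r\leq\Lambda$, a number $\beta_0\in(0,\beta_c)$ and a symmetric probability distribution $J$ on $H=[-r,r]^d$, all independent of $w\in I$, such that $\max J\leq\delta^9$ and the following hold.

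(a) We have $e^{2\beta_0}-1\leq(1-2/\Lambda)\,2w/q$. Moreover $J(y)\leq\Lambda\tau_{H,\beta_0}(0,y)$ for all $y$, and $\sum_y\tau_{H,\beta_0}(x,y)\leq\Lambda$ for all $x$.

(b) There is a kernel $J'\geq0$ of total mass at most $1/2$ such that for all $W\subseteq T$ and $h\geq0$, the function $u_x=\langle s_x\rangle_{W,\beta,h}$, extended by $0$ outside $W$, satisfies $u\leq\Lambda Ju+J'u+\Lambda h$.

(c) If $T$ is large enough and $\|\lambda\|_\infty\leq1/\Lambda$, then $\Cov_\lambda(\sigma_x,\sigma_y)\geq J(y-x)/\Lambda$.
\end{Prop}

\begin{proof}[Proof when $\eps\geq d^{-60}$]
Here $\Lambda=d^{60}$. Let $P$ be the step distribution of simple random walk, and let $J=P^{*r}$. For even $r$ we have $\max J\leq(r/d)^{r/2}$, so a large absolute constant $r$ gives $\max J\leq\delta^9$. Put $\beta_0=1/(4Qd)$. The first inequality in (a) is clear, and $\sum_y\tau_{H,\beta_0}(x,y)\leq\sum_n(2d\beta_0)^n\leq2$. Applying Lemma~\ref{step} $r$ times bounds both $\tau_{H,\beta_0}(0,y)$ and $\Cov_\lambda(\sigma_0,\sigma_y)$ below by $c^{r+1}J(y)$. This proves (a) and (c). By (I3) with $S=\{x\}$ we have $u\leq h+3QPu$. Iterating this gives (b) with $J'=0$.
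\end{proof}

\begin{proof}[Proof when $\eps<d^{-60}$]
Here $\Lambda=1/\eps$. Put $r=\lfloor\Lambda^{1/30}\rfloor\geq d^2$ and $\beta_0=\beta_c-r^{-10}$. The first inequality in (a) holds because $\eps\leq r^{-30}$. Also $\beta\leq\beta_c+r^{-10}$.

\emph{Two-point bounds.} Let $D$ be a cube of side $4dr$. If $\|x\|_\infty\leq2r$, then $|D\cap(D+x)|\geq|D|/2$. Simple random walk spends expected time at most $Cd(dr)^2$ in $D$, as one sees from its first three coordinates. So (I5) gives
\begin{equation}\label{ir}
\sum_{\|x\|_\infty\leq2r}\tau_c(0,x)\leq Cd^3r^2\leq r^4,\qquad\tau_c(0,y)\leq\frac{r^4}{(r/d)^d}\leq r^{4-d/2}\ \text{ if }\|y\|_\infty=r.
\end{equation}
Let $\chi(b)=\max_x\sum_y\tau_{H,b}(x,y)$. Then $\chi(\beta_c)\leq r^4$, and $\chi'\leq2d\chi^2$ by (I2). Hence $\chi(\beta)\leq2r^4$.

\emph{Definition of $J$.} Let $S=[-r+1,r-1]^d$, and put
$$F_b(y)=\1[y\notin S]\;b\sum_{x\in S,\,x\sim y}\tau_{S,b}(0,x),\qquad N(y)=2r^{-9}\beta_0\sum_{u\sim v}\tau_{H,\beta_0}(0,u)\tau_{H,\beta_0}(v,y).$$
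We have $\|N\|_1\leq4/r$. By (I2) we have $\|F_\beta-F_{\beta_0}\|_1\leq Cd/r^2$, and by (I4) we have $\|F_{\beta_c}\|_1\geq1$. A vertex $y\notin S$ has at most one neighbor $x$ in $S$, and $\tau_{H,\beta_0}(0,y)\geq\tau_{S,\beta_0}(0,x)\tanh\beta_0$. Thus $F_{\beta_0}\leq2\tau_{H,\beta_0}(0,\cdot)$. Define
$$J_0=(F_{\beta_0}-2N)_+,\qquad J=J_0/\|J_0\|_1,\qquad J'=F_\beta-J_0 .$$
Then $\frac12\leq\|J_0\|_1\leq2r^4$, and $J'\geq0$ has mass at most $\frac12$. This gives (a). By \eqref{ir} we have $\max J\leq4r^{4-d/2}\leq\delta^9$. Applying (I3) to the set $(x+S)\cap W$ and using (I1), we get $u\leq F_\beta u+\chi(\beta)h$. This gives (b).

\emph{Proof of (c).} Attach a pendant vertex to each $x\in T$ by an edge of weight $a_x$. If $\lambda_x\geq0$, take $a_x=e^{\lambda_x}-1$ and condition the pendant vertex to be red. Otherwise take $a_x=(q-1)(e^{-\lambda_x}-1)$ and condition it not to be red. Then $a_x\leq2\eps$, and $\sigma|_T$ has law $\mu_\lambda$. Let $K^+$ and $K^-$ be the sets of vertices connected to a red and to a non-red pendant vertex, respectively, and let $K=K^+\cup K^-$.

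Given $K^\pm$, the configuration on $T-K$ has law $\PP_{T-K}$. Therefore
$$g_x:=\EE[\sigma_x\mid K^\pm]=\tfrac1q+\big(1-\tfrac1q\big)\1[x\in K^+]-\tfrac1q\1[x\in K^-].$$
By Lemma~\ref{colors}(a) and $q-1\geq1$, the function $\EE[g_x\mid\sigma]$ is increasing in $\sigma$. So $\Cov(g_x,g_y)=\Cov(\EE[g_x\mid\sigma],\sigma_y)\geq0$. The law of total covariance now gives
\begin{equation}\label{cov}
\Cov_\lambda(\sigma_0,\sigma_y)\geq\frac{q-1}{q^2}\,\EE\,\phi_{T-K,q,w}(0\leftrightarrow y)\geq\frac15\,\EE\,\tau_{H-K,\beta_0}(0,y).
\end{equation}

Next we show that $K$ is sparse. In the conditioned measure, opening an edge of weight $w_e$ multiplies the probability of $\omega$ by at most $w_e$. The factor is $w_e/q$ if the edge joins two distinct clusters and one of them contains no pendant vertex. By Holley's criterion, $\omega$ is dominated by the model with $q=2$ in which all pendant vertices are identified. Hence $\PP(z\in K)\leq\langle s_z\rangle_{T,\beta,\eps}$. As $T$ grows this tends to $M(\beta,\eps)$. By (I1) and (I6),
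$$M(\beta,\eps)\leq M(\beta_c,5\eps)\leq Cr^{-10}.$$
So $\PP(z\in K)\leq r^{-9}$ for large $T$. Finally, switch off the couplings of the edges meeting $K$ and integrate (I2). For $y\neq0$ we obtain
$$\EE\,\tau_{H-K,\beta_0}(0,y)\geq\big(\tau_{H,\beta_0}(0,y)-N(y)\big)_+\geq J_0(y)/2 .$$
Together with \eqref{cov} and $J(0)=0$, this proves (c).
\end{proof}

\section{Sorting translates}\label{sec:rough}

For $i\in\Z^d$ let $B_i=Li+[0,L)^d$, and put $\mathcal D_i(f)=\sum_{z\in B_i}\sum_{z'\sim z}(f(z)-f(z'))^2$. We call $i$ \emph{rough} if $\mathcal D_i(J\sigma)\geq\delta L^d$. In this section we prove the following estimate.

\begin{Prop}\label{rough}
For every finite $\Gamma\subset\Z^d$ and all large enough tori $T$,
$$\PP_T(\text{every }i\in\Gamma\text{ is rough})\leq\exp(-\delta^2L^d|\Gamma|).$$
\end{Prop}

For $\xi^1,\dots,\xi^n\in\{0,1\}^T$, let $\xi^{[k]}_x$ be the $k$-th largest of $\xi^1_x,\dots,\xi^n_x$. We use the following extension of the four functions theorem.

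\begin{Th}[Rinott and Saks \cite{RS}, Aharoni and Keich \cite{AK}]\label{RS}
Let $f_k,g_k:\{0,1\}^T\to[0,\infty)$ for $k=1,\dots,n$. If $\prod_kf_k(\xi^k)\leq\prod_kg_k(\xi^{[k]})$ for all $\xi^1,\dots,\xi^n$, then $\prod_k\sum_\xi f_k(\xi)\leq\prod_k\sum_\xi g_k(\xi)$.
\end{Th}

\subsection{A noisy copy of the red set}
Put $\alpha=1/(10\Lambda)$. Given $\sigma$, choose $\xi_x\in\{0,1\}$ independently with $\PP(\xi_x=\sigma_x)=(1+\alpha)/2$. Let $\nu$ be the law of $\xi$. The advantage of $\nu$ is that it contains a long-range ferromagnetic pair interaction.

\begin{Lemma}\label{strict}
Let $\mathcal Q(\xi)=\sum_{z\sim z'}J\xi(z)\,J\xi(z')$. There is a $\kappa\gtrsim1$ such that $\nu e^{-\kappa\mathcal Q}$ is log-supermodular on all large tori.
\end{Lemma}

\begin{proof}
Conditioning on $\xi_z$ adds the field $\pm\ln\frac{1+\alpha}{1-\alpha}$ at $z$, and its absolute value lies in $[2\alpha,3\alpha]$. First let $\|\lambda\|_\infty\leq3\alpha$, and form a noisy copy $\xi$ of $\sigma\sim\mu_\lambda$. The pair $(\sigma,\xi)$ is log-supermodular, so $\xi$ satisfies the FKG inequality. Let $f_x=\EE[\sigma_x\mid\xi]$. By Proposition~\ref{kernel}(c), the function $f_x-\frac{4\alpha}\Lambda J\xi(x)$ is increasing in $\xi$. Since $\Var\xi_z\geq1/5$, we get
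$$\Cov_\lambda(\sigma_x,\sigma_y)\geq\Cov(f_x,f_y)\gtrsim\Cov(J\xi(x),J\xi(y))\geq\frac15\sum_zJ(x-z)J(y-z).$$
By Lemma~\ref{step} it follows that $\Cov_\lambda(\sigma_x,\sigma_y)\gtrsim\mathcal K(x,y):=\sum_{z\sim z'}J(x-z)J(y-z')$.

Now let $x\neq y$, and let $(p_{ij})$ be the conditional $\nu$-law of $(\xi_x,\xi_y)$ given the other coordinates. For some $\|\lambda\|_\infty\leq3\alpha$ we have
$$\ln\frac{p_{11}p_{00}}{p_{10}p_{01}}\geq p_{11}p_{00}-p_{10}p_{01}=\alpha^2\Cov_\lambda(\sigma_x,\sigma_y)\gtrsim\mathcal K(x,y).$$
The corresponding mixed second difference of $\mathcal Q$ is $2\mathcal K(x,y)$, and the lemma follows.
\end{proof}

\subsection{The cost of a profile}
Let $U=\bigcup_{i\in\Gamma}B_i$, and let $U^+$ be $U$ together with its neighbors. Put $\mathcal D=\sum_{i\in\Gamma}\mathcal D_i$.

\begin{Lemma}\label{profile}
Let $g:U^+\to[0,1]$, and let $\mathcal E$ be the event that $|J\xi-g|\leq2\delta^2$ on $U^+$. Then
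$$\nu(\mathcal E)\leq e^{-\kappa\Delta},\qquad\text{where }\ \Delta=\tfrac12\mathcal D(g)-16d\delta^2|U|.$$
\end{Lemma}

\begin{proof}
Consider the $n=2|T|$ maps $a:x\mapsto\pm x+v$ of the torus. They preserve $\nu$ and commute with $J$. For each $a$ take any $\xi^a\in\mathcal E_a=\{\xi\circ a:\xi\in\mathcal E\}$. We claim that
\begin{equation}\label{gain}
\sum_k\mathcal Q(\xi^{[k]})-\sum_a\mathcal Q(\xi^a)\geq n\Delta .
\end{equation}
The left side equals $\sum_{z\sim z'}\sum_{x,y}J(x-z)J(y-z')\min(n_{xy},n_{yx})$, where $n_{xy}$ is the number of $a$ with $\xi^a_x=1$ and $\xi^a_y=0$.

Fix $z\sim z'$, and let $\iota(x)=z+z'-x$. Split the maps into the pairs $\{a,a'\}$ with $a'=a\iota$. However each pair is ordered, we have
$$\min(n_{xy},n_{yx})\geq\sum_{\text{pairs}}(\xi^a_x-\xi^{a'}_x)_+(\xi^{a'}_y-\xi^a_y)_+ .$$
So the term of $(z,z')$ is at least
$$\sum_{\text{pairs}}\big(J\xi^a(z)-J\xi^{a'}(z)\big)_+\big(J\xi^{a'}(z')-J\xi^a(z')\big)_+ .$$
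Suppose that the edge $\{az,az'\}$ meets $U$, and order the pair so that $t=g(az)-g(az')\geq0$. As $a'z=az'$ and $a'z'=az$, both factors are at least $t-4\delta^2$. Their product is therefore at least $t^2-8\delta^2$. As the pair varies, $\{az,az'\}$ runs once through all edges parallel to $zz'$. There are $n$ choices of $(z,z')$ in each coordinate direction, so \eqref{gain} follows.

Sorting can be carried out by repeatedly replacing two configurations by their maximum and minimum. Hence Lemma~\ref{strict} and \eqref{gain} give $\prod_a\nu(\xi^a)\leq e^{-\kappa n\Delta}\prod_k\nu(\xi^{[k]})$. Apply Theorem~\ref{RS} to the functions $\nu\1_{\mathcal E_a}$ and $e^{-\kappa\Delta}\nu$. It gives $\nu(\mathcal E)^n\leq e^{-\kappa n\Delta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rough}]
We first count profiles by the usual random sampling argument. On $B_i$ and its neighbors, $J\xi$ depends on at most $2L^d$ coordinates. Keep each of these coordinates at which $\xi=1$ with probability $\delta^2$, and let $A$ be the set kept. By Hoeffding's inequality,
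$$\PP\big(|\delta^{-2}J\1_A(z)-J\xi(z)|>\delta^2\big)\leq2\exp(-2\delta^8/\max J)\leq2e^{-2/\delta}.$$
So some $A$ with $|A|\leq4\delta^2L^d$ approximates $J\xi$ within $\delta^2$ at all these points $z$. There are at most $\exp(\Lambda\delta^2L^d)$ such sets. Thus the configurations split into at most $\exp(\Lambda\delta^2|U|)$ classes, within each of which $J\xi$ varies by at most $2\delta^2$ on $U^+$.

Let $\mathcal H$ be the event $\mathcal D(J\xi)\geq\frac12\alpha^2\delta|U|$. For each class meeting $\mathcal H$, apply Lemma~\ref{profile} with $g=J\xi$ for one $\xi\in\mathcal H$ of that class. This gives
$$\nu(\mathcal H)\leq\exp\big(\Lambda\delta^2|U|-\kappa\alpha^2\delta|U|/5\big).$$
If every $i\in\Gamma$ is rough, then $\EE[\mathcal D(J\xi)\mid\sigma]\geq\alpha^2\delta|U|$ by Jensen's inequality. Since $\mathcal D(J\xi)\leq2d|U|$, we then have $\PP(\mathcal H\mid\sigma)\geq\alpha^2\delta/(4d)$. The probability in question is therefore at most $4d\,\nu(\mathcal H)/(\alpha^2\delta)\leq e^{-\delta^2|U|}$.
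\end{proof}

\section{Small magnetization}\label{sec:flat}

In this section $T=T_L$, $V=L^d$ and $\PP=\PP_T$. Note that $X_0V\geq\sqrt V$. Let $\mathcal F$ be the event that $m/2\leq J\psi\leq3m$ outside a set of density at most $X_0$.

\begin{Prop}\label{flat}
We have $\PP(\mathcal F)\leq e^{-X_0V}$.
\end{Prop}

\subsection{Large clusters repel each other}
The next lemma is a large deviation form of the argument of \cite{AKN}. The use of random seeds follows Hutchcroft's two-ghost inequality \cite{Hut}.

\begin{Lemma}\label{repel}
Let $n\geq1$ and $X\geq X_0$. With probability at least $1-e^{-XV}$ the following holds. Whenever the clusters of size at least $n$ are divided into two families with unions $K$ and $K^*$, we have
$$\langle\1_K,J\1_{K^*}\rangle\lesssim|K|/\sqrt n+\sqrt n\,XV .$$
\end{Lemma}

\begin{proof}
Fix an integer $k\geq XV$ and a set $A$ with $|A|\leq k$. Let $K$ be the union of the clusters meeting $A$, and let $K^*$ be the union of the other clusters of size at least $n$. Put $\rho=\Lambda^{C_0}k\sqrt n$, and let
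$$\mathcal B=\{|K|\leq kn,\ \langle\1_K,J\1_{K^*}\rangle\geq\rho\}.$$
We show that $\PP(\mathcal B)\leq e^{-3\Lambda k}$ if $C_0$ is a large absolute constant. There are at most $(e/X_0)^k\leq e^{\Lambda k}$ choices of $A$. So the lemma follows from a union bound over $k$ and $A$, taking $k=\lceil|K|/n+XV\rceil$ for a given $K$.

\emph{Step 1: seeds for the second family.} Put each vertex into a set $A'$ independently with probability $1/(2n)$. Let $K'$ be the union of the clusters meeting $A'$. Given $\omega\in\mathcal B$, the set $A'$ misses $K$ with probability at least $e^{-k}$. Independently, it meets each cluster of $K^*$ with probability at least $1/3$. Since $\langle\1_K,J\1_{K'}\rangle\leq V$, we can fix $A'$ so that the event
$$\cO=\{K\cap K'=\emptyset,\ |K|\leq kn,\ \langle\1_K,J\1_{K'}\rangle\geq\rho/6\}$$
satisfies $\PP(\cO)\geq e^{-k}\PP(\mathcal B)/V$.

\emph{Step 2: overlap forces contact.} Let $G'=T-K-K'$. Let $\partial K$ and $\partial K'$ be the sets of vertices of $G'$ adjacent to $K$ and to $K'$, respectively. For $a\in K$ and $a'\in K'$ put $H_a=a+H$. Apply (I3) in $H_a$ with $S=H_a\setminus K'$, and then in $H_a\setminus K'$ with $S=H_a\cap G'$. At inverse temperature $\beta_0$ this gives
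$$\tau_{H_a}(a,a')\leq\sum_{x\in K,\ z\in K'}\tau_{H_a}(a,x)\Big(\beta_0\1[x\sim z]+\beta_0^2\sum_{v\sim x,\ y\sim z}\tau_{G'}(v,y)\Big)\tau_{H_a}(z,a').$$
Sum over $a'$ and then over $a$, using Proposition~\ref{kernel}(a). We get
\begin{equation}\label{contact}
\langle\1_K,J\1_{K'}\rangle\lesssim e(K,K')+\sum_{v\in\partial K,\ y\in\partial K'}\tau_{G',\beta_0}(v,y).
\end{equation}

Given $K$ and $K'$, the configuration on $G'$ has law $\phi_{G',q,w}$. Delete each of its open edges with probability $1/\Lambda$. By Holley's criterion and the first inequality of Proposition~\ref{kernel}(a), the result dominates $\phi_{G',2,e^{2\beta_0}-1}$. Let $j(v,y)$ be the number of edges that are pivotal for $v\leftrightarrow y$. All of them must survive for the connection to survive, so
\begin{equation}\label{thin}
\tau_{G',\beta_0}(v,y)\leq\EE\big[\1[v\leftrightarrow y](1-1/\Lambda)^{j(v,y)}\,\big|\,K,K'\big].
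\end{equation}

Take $\omega\in\cO$, $v\in\partial K$ and $y\in\partial K'$ with $v\leftrightarrow y$, and open one edge from $y$ to $K'$. The probability of the configuration is multiplied by $w/q$. The new configuration lies in $\cO$, and in it $v$ is a vertex of $K'$ adjacent to $K$. Seen from $v$, the new edge is the $(j(v,y)+1)$-st pivotal edge for $v\leftrightarrow A'$. So $(\omega,v,y)$ can be recovered from the new configuration, $v$ and $j(v,y)$. Summing the geometric series in $j$, we obtain
$$\EE\Big[\1_\cO\sum_{v\in\partial K,\ y\in\partial K'}\1[v\leftrightarrow y](1-1/\Lambda)^{j(v,y)}\Big]\leq\frac{q\Lambda}w\,\EE[\1_\cO\,e(K,K')].$$
With \eqref{contact} and \eqref{thin}, this shows that $\EE[e(K,K')\mid\cO]\geq4q\rho'$ for some $\rho'\gtrsim\rho$. Here $\rho'\geq1$ if $C_0$ is large.

\emph{Step 3: contact is unlikely.} Since $e(K,K')\leq dV$, given $\cO$ we have $e(K,K')\geq2q\rho'$ with probability at least $1/(dV)$. Given such an $\omega$, all of $K$ is red with probability at least $q^{-k}$. Independently, $e(K,K'\cap R)\geq\rho'$ with probability at least $1/(dV)$. Thus the event
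$$\cO'=\cO\cap\{K\subseteq R,\ e(K,K'\cap R)\geq\rho'\}$$
has probability at least $q^{-k}(dV)^{-2}\PP(\cO)$.

Condition on $R$, so that $\omega$ is Bernoulli percolation on $R$. Explore the clusters of $A$ in $R$ edge by edge, for at most $2dkn$ steps. Let $S_1$ be the sum of $\1[e\in\omega]-p$ over the examined edges. Define $S_2$ in the same way, but after first revealing $K'\cap R$ and deleting it from the graph. Both are martingale sums. On $\cO'$ the two explorations differ exactly by the closed edges between $K$ and $K'\cap R$, so $S_2-S_1\geq p\rho'$. The Azuma--Hoeffding inequality gives
$$\PP(\cO')\leq2\exp\big(-p^2\rho'^2/(4dkn)\big)\leq2\exp(-\Lambda^{2C_0-C}k).$$
As $k\geq\sqrt V$, we conclude that $\PP(\mathcal B)\leq d^2V^3(eq)^k\PP(\cO')\leq e^{-3\Lambda k}$.
\end{proof}

\subsection{The grey set predicts the magnetization}
Let $\cL$ be the union of the clusters of size at least $n_2=m^{-9/4}$. Call the other clusters \emph{small}, and put $\Sigma=V^{-1}\sum|\mathsf C|^2$, where the sum is over the small clusters $\mathsf C$. For $\zeta\in\{\psi,\gamma,s\}$ let $\zeta'=\zeta\1_{T\setminus\cL}$. For $X_0\leq X\leq m^{10}$, let $\cG_X$ be the event that
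\begin{enumerate}
\item[(G1)] the conclusion of Lemma~\ref{repel} holds for $n_1=m^{-1}$ and for $n_2$,
\item[(G2)] $\overline{(J\zeta')^2}\lesssim n_2X$ and $|\overline{\zeta'}|\lesssim\sqrt{\Sigma X}$ for each $\zeta\in\{\psi,\gamma,s\}$.
\end{enumerate}
With suitable implicit constants, $\PP(\cG_X)\geq1-e^{-XV}$. To see this for (G2), condition on $\omega$. The values of $\zeta$ on the clusters are independent, centered and bounded by $2\Lambda$. The second bound is then Hoeffding's inequality. For the first, $\|J\zeta'\|_2$ is a convex $\sqrt{n_2}$-Lipschitz function of these values, and
$$\EE\big[\|J\zeta'\|_2^2\,\big|\,\omega\big]\lesssim\sum_{\mathsf C\text{ small}}\|J\1_{\mathsf C}\|_2^2\leq n_2V\max J\leq n_2XV .$$
So the bound follows from Talagrand's Gaussian concentration inequality for convex Lipschitz functions of bounded independent variables \cite{Tal}.

Call $W$ \emph{$X$-flat} if $m/4\leq J\gamma\leq4m$ outside a set of density at most $m^{-7}X$. Put
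$$\eta(X)=m^{-0.9}\sqrt X+m^{-11}X .$$

\begin{Lemma}\label{predict}
Suppose that $\cG_X$ holds.

(a) If $W$ is $X$-flat, then $\overline s\leq\overline\gamma+\eta(X)$, and the set $\{|Js|>5m\}$ has density at most $m^{-11}X$.

(b) If $\mathcal F$ holds, then $W$ is $X$-flat and $\overline s\geq\overline\gamma-\eta(X)$.
\end{Lemma}

\begin{proof}
By (G2), all three functions $|J\zeta'|$ are at most $m/100$ outside a set of density $m^{-5}X$. We also use the following consequence of (G1). Divide $\cL$ into two unions of clusters $K$ and $K^*$, and suppose that $J\1_{K^*}\geq m/5$ outside a set of density $t$. Then $\frac m5(\overline K-t)\lesssim m^{9/8}\overline K+m^{-9/8}X$, and hence
\begin{equation}\label{onecolor}
\overline K\leq2t+m^{-3}X .
\end{equation}

(a) Let $K=\cL\setminus W$ and $K^*=\cL\cap W$. We have $J\1_{K^*}\geq J\gamma-J\gamma'$, so \eqref{onecolor} gives $\overline K\lesssim m^{-7}X$. Note that
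\begin{equation}\label{identity}
\1_\cL=\gamma-\gamma'+(q/\eps)\1_K .
\end{equation}
By Markov's inequality, $m/5\leq J\1_\cL\leq4.1m$ and $|Js|\leq J\1_\cL+|Js'|\leq5m$ outside a set of density $m^{-9}X\leq m$. In particular $\overline\cL\leq6m$.

Let $\mathcal M$ be the union of the clusters with size in $[n_1,n_2)$. Apply (G1) with $n_1$ to the division into $\cL$ and $\mathcal M$. As $J$ is symmetric, it gives $\frac m5(\overline{\mathcal M}-m)\lesssim m^{3/2}$. Thus $\overline{\mathcal M}\lesssim m^{1/2}$, and
\begin{equation}\label{Sigma}
\Sigma\leq n_1+n_2\overline{\mathcal M}\lesssim m^{-7/4}.
\end{equation}
Now $\overline s\leq\overline\cL+|\overline{s'}|\leq\overline\gamma+\eta(X)$ by \eqref{identity}, \eqref{Sigma} and (G2).

(b) Let $K=\cL\setminus R$ and $K^*=\cL\cap R$. We have $J\1_{K^*}\geq J\psi-J\psi'$, so \eqref{onecolor} gives $\overline K\lesssim m^{-5}X$. The functions $\psi$, $\gamma$ and $s$ agree on $K^*$. Hence $|J\gamma-J\psi|\leq|J\gamma'|+|J\psi'|+4\Lambda J\1_K$, which is at most $m/4$ outside a set of density $\lesssim m^{-6}X$. So $W$ is $X$-flat, and \eqref{Sigma} holds. Finally $|\overline s-\overline\gamma|\leq|\overline{s'}|+|\overline{\gamma'}|+4\Lambda\overline K\leq\eta(X)$.
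\end{proof}

\subsection{A lower bound on the susceptibility}
The graph $W$ has no symmetries, so we need a pointwise version of the inequality of \cite{ABF}. The proof below uses the method of \cite{DT}.

\begin{Lemma}\label{ABF}
Consider $\langle\cdot\rangle_{G,b,h}$ on any finite graph. Let $u_x=\langle s_x\rangle$ and $c(x,y)=\langle s_xs_y\rangle-u_xu_y$. Then
$$u_x\leq u_x^3+\sum_yc(x,y)\Big(h+b\sum_{z\sim y}u_z^3\Big).$$
\end{Lemma}

\begin{proof}
We use random currents on $G$ with a ghost vertex, and the switching lemma, see \cite{DT}. For a pair of currents, let $\mathcal S$ be the set of vertices not connected to the ghost in their sum. Let $\mathbf E$ be the expectation for two independent sourceless currents. Let $\mathbf E^{xy}$ be the same weighted sum, with the same normalization, but with sources $\{x\}\triangle\{y\}$ in the first current. The switching lemma gives
$$\mathbf E\,\1[x\notin\mathcal S]=u_x^2,\qquad\mathbf E^{xy}\,\1[x\in\mathcal S]=c(x,y).$$
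Given $\mathcal S$, the currents inside $\mathcal S$ are constrained only by their sources. So for every function $F$,
$$\mathbf E\big[\tau_{\mathcal S,b}(x,y)F(\mathcal S)\big]=\mathbf E^{xy}\big[\1[x\in\mathcal S]F(\mathcal S)\big].$$
For $F=1$ this equals $c(x,y)$. For $F=\1[z\notin\mathcal S]$, condition on the cluster $\mathsf C$ of $x$ on the right side. Outside $\mathsf C$ there are two sourceless currents. They connect $z\notin\mathsf C$ to the ghost with probability $\langle s_z\rangle_{G-\mathsf C,b,h}^2\leq u_z^2$. So this choice of $F$ gives at most $c(x,y)u_z^2$. Now apply the second inequality of (I3) with $S=\mathcal S$ on the event $x\in\mathcal S$, and take expectations.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flat}]
Suppose that $\PP(\mathcal F)>e^{-X_0V}$. For $X>m^{10}$ let $\cG_X$ be the sure event. Lemma~\ref{predict}(a) is trivially true for these $X$.

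\emph{Choice of $W$.} The event $\mathcal A=\mathcal F\cap\cG_{2X_0}$ has probability at least $\frac12e^{-X_0V}$. So $\PP(\mathcal A\mid W)\geq e^{-2X_0V}$ with probability at least $\frac14e^{-X_0V}$. By Markov's inequality, outside an event of probability $2e^{-2X_0V}$ we have $\PP(\cG_{2jX_0}^c\mid W)\leq e^{-jX_0V}$ for all integers $j\geq2$. Fix a $W$ with both properties. By Lemma~\ref{predict}(b) it is $X$-flat for all $X\geq2X_0$. In particular $\overline\gamma\geq0.24m$.

Let $Y=2jX_0$, where $j\geq2$ is the least integer for which $\cG_{2jX_0}$ holds. Then
\begin{equation}\label{Y}
\EE[e^{YV/4}\mid W]\leq e^{2X_0V},\qquad\overline s\leq\overline\gamma+\eta(Y),\qquad\overline{\{|Js|>5m\}}\leq m^{-11}Y .
\end{equation}

\emph{Adding a field.} Put $D=m^{-1.8}h_0^2$, and recall that $X_0=h_0^2$. For $0\leq h\leq3h_0$ we have $h\eta(Y)\leq Y/8+CD$. So by \eqref{Y},
\begin{equation}\label{tilt}
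\EE\big[e^{hV(\overline s-\overline\gamma)+YV/8}\,\big|\,W\big]\leq e^{CDV}.
\end{equation}
Consider the convex function $f(h)=V^{-1}\ln\EE[e^{hV(\overline s-\overline\gamma)}\mid W]$. Restricting to $\mathcal A$ and using Lemma~\ref{predict}(b), we get $f(h)\geq-2X_0-h\eta(2X_0)\geq-CD$. Together with \eqref{tilt}, this gives $|f|\leq CD$ on $[0,3h_0]$. Hence $|f'|\leq CD/h_0$ on $[h_0,2h_0]$, and we can fix an $h$ in this interval with $f''(h)\leq CD/h_0^2$.

Let $u$ and $c$ be as in Lemma~\ref{ABF} for $\langle\cdot\rangle_{W,\beta,h}$, extended by $0$ outside $W$. Put $\chi_y=\sum_xc(x,y)=\partial_hu_y$. By Lemma~\ref{colors}(a) and the concavity in (I1),
\begin{equation}\label{uchi}
\overline u=\overline\gamma+f'(h)\geq m/5,\qquad\overline\chi=f''(h)\leq Cm^{-1.8},\qquad0\leq\chi_y\leq1/h_0 .
\end{equation}

\emph{The magnetization is small almost everywhere.} Tilt $\PP(\cdot\mid W)$ by $e^{hV\overline s}$. By \eqref{tilt}, the lower bound on $f$ and Jensen's inequality, $Y$ has mean at most $CD$ in the tilted measure. So \eqref{Y} gives $\overline{(Ju-5m)_+}\leq m^{-13}h_0^2$. Put $m'=12\Lambda m$. Proposition~\ref{kernel}(b) implies $(u-m')_+\leq\Lambda(Ju-5m)_++J'(u-m')_+$. Since $J'$ has mass at most $1/2$, averaging yields
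\begin{equation}\label{excess}
\overline{(u-m')_+}\lesssim m^{-13}h_0^2 .
\end{equation}

\emph{The contradiction.} Average the inequality of Lemma~\ref{ABF} over $x$, and use $u^3\leq m'^3+3(u-m')_+$. By \eqref{uchi} and \eqref{excess},
$$\frac m5\leq\overline u\lesssim m^3+(h_0+m^3)\,\overline\chi+\frac1{h_0}\,\overline{(u-m')_+}\lesssim m^{1.2}.$$
This is impossible by the choice of $C_*$.
\end{proof}

\section{The phase transition}\label{sec:proof}

Let $a_i$ be the average of $J\psi$ over $B_i$. An index $i$ that is not rough is called \emph{low} if $a_i<m$, \emph{intermediate} if $m\leq a_i\leq2m$, and \emph{high} if $a_i>2m$. Rough and intermediate indices are called \emph{bad}. Put $\varrho=\exp(-L^{d/2})$.

\begin{Lemma}\label{bad}
A low and a high index are never adjacent. For every finite $\Gamma\subset\Z^d$ and all large tori $T$, we have $\PP_T(\text{every }i\in\Gamma\text{ is bad})\leq\varrho^{|\Gamma|}$.
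\end{Lemma}

\begin{proof}
If $i$ is not rough, then $\mathcal D_i(J\psi)\leq4\delta L^d$. For two adjacent such indices $i$ and $j$, the Cauchy--Schwarz inequality gives $|a_i-a_j|\leq4L\sqrt\delta<m$. This proves the first claim.

Let $i$ be intermediate. The Poincar\'e inequality for a box gives $\sum_{B_i}(J\psi-a_i)^2\leq4\delta L^{d+2}$. So $m/2\leq J\psi\leq3m$ on all but a fraction $16\delta L^2/m^2\leq X_0/2$ of $B_i$. Regard $\sigma|_{B_i}$ as a configuration on $T_L$. This changes $J\psi$ on a fraction at most $2dr/L\leq X_0/2$ of the box, so the configuration lies in $\mathcal F$.

By deleting and adding at most $3dL^{d-1}$ edges per box, we can turn the boxes indexed by $\Gamma$ into isolated copies of $T_L$. By Lemma~\ref{colors}(c) and Proposition~\ref{flat},
$$\PP_T(\text{every }i\in\Gamma\text{ is intermediate})\leq\big((1+w)^{3dL^{d-1}}e^{-X_0L^d}\big)^{|\Gamma|}\leq e^{-\delta^2L^d|\Gamma|}.$$
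If all of $\Gamma$ is bad, then at least half of it is rough or at least half of it is intermediate. With Proposition~\ref{rough}, the probability of this is at most $2^{|\Gamma|+1}e^{-\delta^2L^d|\Gamma|/2}\leq\varrho^{|\Gamma|}$ for $\Gamma\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first note that coloring commutes with local limits, provided the limit has at most one infinite cluster. Indeed, the law of the colors on a finite set depends only on which of its vertices are connected. This can be read off inside a large box, unless two of these vertices reach the boundary of the box without being connected in it. The limiting probability of that event tends to $0$ as the box grows.

Let $w\in I$ be such that $\phi^0_{q,w}=\phi^1_{q,w}$. Then the torus measures converge to this measure. So Lemma~\ref{bad} holds for its colored version $\PP_w$. Let $\PP^+_w$ be the version in which the infinite cluster, if there is one, is red. Then $\PP^+_w\leq q\,\PP_w$ as measures, and $\EE^+_wa_0=\theta(w)$. The measure $\PP^+_w$ is mixing, being a factor of the product of a mixing measure and an i.i.d.\ field.

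We now use the Peierls argument. Call two indices $*$-adjacent if their $\ell^\infty$-distance is $1$. By Lemma~\ref{bad}, all $*$-components of bad indices are almost surely finite. If $0$ is low and $i$ is high, then every path between them contains a bad index. So one of these components separates $0$ or $i$ from infinity, see \cite{Tim}. This has $\PP_w$-probability at most $2\sum_{k\geq1}k(e3^d\varrho)^k\leq\sqrt\varrho$. Letting $i\to\infty$, we get
$$\PP^+_w(0\text{ is low})\;\PP^+_w(0\text{ is high})\leq q\sqrt\varrho,\qquad\PP^+_w(0\text{ is bad})\leq q\varrho .$$
So one of the two factors on the left is at least $1-m^2$. We have $|a_0|\leq1$, and coloring the infinite cluster red can only increase $a_0$. Hence one of the following holds:
\begin{align}
\theta(w)&\leq1.1m\quad\text{and}\quad\PP_w(a_0>2m)\leq m^2,\label{low}\\
\theta(w)&\geq1.9m\quad\text{and}\quad\PP_w(a_0>2m)\geq1/(2q).\label{high}
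\end{align}

Both cases occur. By comparison with $q=2$ and (I6), we have $\theta(w_I)=0$. So by right-continuity $\theta<m$ near the left end of $I$. At the right end $2w/q=(1+\eps/q)w_I$. The other comparison and (I4) then give $\theta\gtrsim1$, and hence $\theta>2m$, near the right end.

Therefore $w_t=\inf\{w\in I:\theta(w)>1.5m\}$ lies in the interior of $I$. For all but countably many $w\in I$, \eqref{low} holds if $w<w_t$, and \eqref{high} holds if $w>w_t$. So $\theta$ jumps by at least $0.8m$ at $w_t$, which proves (ii). Along these $w$ the measures converge to $\phi^0_{q,w_t}$ from the left and to $\phi^1_{q,w_t}$ from the right. The colored versions of the two limits give the local event $\{a_0>2m\}$ different probabilities. Thus $\phi^0_{q,w_t}\neq\phi^1_{q,w_t}$, which proves (i).
\end{proof}

\section{Selected remarks}\label{sec:remarks}

\subsection{The role of $q>2$}
The sorting argument of Section~\ref{sec:rough} needs only $q\geq2$. The strict inequality is needed for the function $\gamma$, which exists only if grey has positive probability. Using it costs powers of $1/(q-2)$. These are affordable because the critical Ising two-point function decays with an exponent proportional to $d$, while all our losses have exponents independent of $d$.

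\subsection{What is not proved here}
The full conjecture in \cite[Section 6.4]{Gri} goes beyond Theorem~\ref{main} in three ways. It concerns all $d\geq6$ and all $q>2$, whereas our $d_0$ is very large and depends on the upper bound $Q$. It predicts that $w_t$ is the percolation threshold and the only point of non-uniqueness, whereas we prove $\theta(w_t-)\leq1.1m$ and not $\theta(w_t-)=0$. Finally, it predicts a continuous transition for $1\leq q<2$, a range that our coloring does not cover.

\end{document}
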